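\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Crit}{Crit}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\begin{document}

\title[Exponential sums with a general leading form]{Optimal bounds for exponential sums modulo $N$ with a general leading form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11L07; Secondary 11S40}
\keywords{Bounds for exponential sums, Igusa's conjecture on exponential sums, local zeta functions, Parsell--Vinogradov systems, log resolutions}

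\begin{abstract}
Cluckers and Nguyen conjectured that the normalized exponential sums modulo $N$ of a polynomial of degree $d$ in $n$ variables with smooth leading form are $\ll N^{-n/d+\varepsilon}$. We prove this when $d\ge 5$, $n$ is large in terms of $d$, and the leading form lies outside a fixed hypersurface. The terms of lower degree are arbitrary, no prime is excluded, one can take $\varepsilon=0$, and the constant depends only on the leading form. For powers of any fixed prime the result holds for all $d\ge 3$. In this setting the exponent $n/d$ is attained only by translates of forms.
\end{abstract}

\maketitle

\section{Introduction}

Consider a polynomial $f\in\ZZ[x_1,\ldots,x_n]$ of degree $d>1$. Call its homogeneous part $f_d$ of degree $d$ the leading form, and let $s$ be the dimension of the critical locus $\Crit(f_d)\subset\CC^n$. Building on conjectures of Igusa \cite{Igusa}, Cluckers and Nguyen \cite{CN} predicted that the exponential sums of $f$ modulo $N$ decay with exponent $(n-s)/d$, whatever the terms of lower degree may be. The case $s=0$ is already hard, because those terms can create very complicated singularities. In this paper we prove the prediction, in its sharpest form, for general leading forms in many variables.

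\subsection{}
Given $N\ge 1$ and a primitive $N$-th root of unity $\xi$, write
$$
E_f(N,\xi):=\Big|\frac1{N^n}\sum_{x\in(\ZZ/N\ZZ)^n}\xi^{f(x)}\Big|.
$$

\begin{conj}[\cite{CN}]\label{con1}
For each $\varepsilon>0$ one has $E_f(N,\xi)\ll_{f,\varepsilon} N^{-\frac{n-s}{d}+\varepsilon}$.
\end{conj}

It is also asked in \cite[Section 1]{CN} whether one can take $\varepsilon=0$, and whether the constant can be chosen independently of the terms of lower degree. Our main result gives both.

\begin{thm}\label{main}
Let $d\ge 3$ and $n\ge 2^{18d^2}$. In the space of forms of degree $d$ in $n$ variables there is a dense Zariski open subset $U_{n,d}$, defined over $\QQ$ and consisting of smooth forms, such that the following holds for every $f\in\ZZ[x_1,\ldots,x_n]$ of degree $d$ with $f_d\in U_{n,d}$.
\begin{enumerate}
\item For every prime $p$ there is $c_p$, depending only on $p$ and $f_d$, such that
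$$
E_f(p^m,\xi)\le c_p\,p^{-mn/d}\quad\text{for all $m\ge1$ and all $\xi$.}
$$
\item If $d\ge5$, then there is $c$, depending only on $f_d$, such that
$$
E_f(N,\xi)\le c\,N^{-n/d}\quad\text{for all $N\ge1$ and all $\xi$.}
$$
\item Suppose that $f$ is not of the form $f_d(x-a)+a_0$ with $a\in\CC^n$ and $a_0\in\CC$. Then in (1) and (2) one can replace $n/d$ by $n/d+\eta$ for some $\eta=\eta(n,d)>0$, with constants now depending on $f$.
\end{enumerate}
\end{thm}

The exponent in (2) is optimal for every $f_d\in U_{n,d}$, since $E_{f_d}(p^d,\xi)=p^{-n}$ for all large $p$. Singular leading forms are reached by slicing.

\begin{cor}
Suppose that $d\ge5$, that $n-s\ge 2^{18d^2}$, and that $f_d(Ty)$ lies in $U_{n-s,d}$ for some $T\in\ZZ^{n\times(n-s)}$. Then Conjecture \ref{con1} holds for $f$, with $\varepsilon=0$ and with a constant depending only on $f_d$.
\end{cor}
\begin{proof}
The normalized sum for $f$ is the average over $x$ of the normalized sums for the polynomials $y\mapsto f(x+Ty)$. All of these have leading form $f_d(Ty)$.
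\end{proof}

\subsection{}
Let us compare with earlier work. For all $N$, Birch \cite{Birch} obtained the exponent $(n-s)/(2^{d-1}(d-1))$ for forms, and Nguyen \cite{Ng} obtained $(n-s)/(2(d-1))$ for all $f$. In \cite{CN}, Conjecture \ref{con1} is verified when $d=2$, when $n\le4$, when $n-s\le d$ (using \cite{CMN}), when $f$ is non-degenerate for its Newton polyhedron, and when $N$ is $(d+2)$-th power free. Smooth forms go back to Igusa \cite{Igusa}; see \cite{NY} for recent work on weighted homogeneous polynomials. The survey \cite[Section 1.1]{Cl} records the conjecture as open even for a fixed prime and with $s=0$.

Non-degeneracy restricts all the coefficients of $f$, whereas Theorem \ref{main} restricts only $f_d$. For instance, $f$ may have a singular point whose tangent cone is any prescribed form of degree less than $d$. As explained in \cite[Section 1]{Ng}, a particular difficulty lies with small primes, where no resolution with good reduction is available. Our argument treats small and large primes together.

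\subsection{}
We do not prove Conjecture \ref{con1} in full. Our method says nothing about leading forms outside $U_{n,d}$, or about small $n$. The set $U_{n,d}$ comes from Bertini's theorem and is not explicit.

\subsection{}
The main step is Proposition \ref{prop:few}. It gives almost square root cancellation after removing very few residue classes modulo $p$, uniformly in the terms of lower degree. To prove it we sum a high moment over all choices of these terms. This leads to one oscillatory integral on a Vinogradov-type variety that does not depend on $f$, and there a general leading form is handled by Bertini's theorem. The sum over the terms of lower degree is affordable because they have about $n^{d-1}$ coefficients while the leading form has about $n^d$; here we use the mean value theorem of Guo and Zhang \cite{GZ}. Iterating the proposition leaves so few balls that the weak decay from Weyl differencing disposes of all but one of them.

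Combining moments with lower bounds for Hilbert functions is familiar from the study of random polynomials over finite fields, see \cite{BHL}. Lemma \ref{lem:bertini} is a variant of computations of Igusa \cite{Igusa} and Denef \cite{Denef}, close in spirit to \cite{AD}.

\subsection{Notation}\label{notation}
Throughout, $d\ge3$ and $n\ge 2^{18d^2}$. Put
$$
\kappa=\frac1{2^{d+1}d},\qquad \delta=\frac{\kappa}{400d},\qquad t=\lfloor\delta^3n\rfloor,\qquad L=\binom t{d-1},
$$
$$
K=n\binom{n+d-1}{d-2},\qquad r=(d-1)\binom{n+d-1}{d-2}.
$$
One has $r\le d(2n)^{d-2}$, $L\ge(\delta^3n/2d)^{d-1}$ and $n\ge(4d/\delta^3)^d$. It follows that
\begin{equation}\label{sizes}
4r\le\delta L,\qquad K+1\le\delta nL,\qquad \delta n\ge4,\qquad \delta<10^{-3}.
\end{equation}

For a prime $p$, let $\psi$ be the standard additive character of $\QQ_p$, with kernel $\ZZ_p$. Give $\ZZ_p$ volume $1$, and let $\ord$ of a tuple be the minimum of the valuations of its entries. For $g\in\QQ_p[x_1,\ldots,x_n]$ put $I(g)=\int_{\ZZ_p^n}\psi(g(x))dx$. For a ball $B=x+p^j\ZZ_p^n$, said to have radius $p^{-j}$, let $I_B(g)$ be the mean value of $\psi(g)$ on $B$.

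We write $F$ for a form of degree $d$ over $\ZZ$, which plays the role of $f_d$. Say that $g$ has \emph{level} $k$ if
$$
g=up^{-k}F+P,\qquad u\in\ZZ_p^\times,\quad P\in\QQ_p[x],\quad\deg P<d.
$$
There is no restriction on the size of $P$. If $g$ has level $k$, then $y\mapsto g(x+p^jy)$ has level $k-jd$. If $f_d=F$, then $E_f(p^m,\xi)=|I(up^{-m}f)|$ for a unit $u$, and $up^{-m}f$ has level $m$.

\section{Link with the monodromy conjecture}

Let $\mu_m$ be the volume of $\{x\in\ZZ_p^n\mid\ord f(x)\ge m\}$. The series $P_{f,p}(T)=\sum_{m\ge0}\mu_mT^m$ is a rational function by \cite{Igusa}. To a pole $T_0$ one attaches $t_0=-\log_p|T_0|$, and the strong monodromy conjecture predicts that $t_0$ is a root of the Bernstein--Sato polynomial of $f$. Recall that $-1$ is always such a root. For the polynomials of Theorem \ref{main}, the conditional statements of \cite[Section 2]{CN} become unconditional.

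\begin{prop}
Let $f$ be as in Theorem \ref{main}, let $p$ be any prime, and let $T_0$ be a pole of $P_{f,p}$. Then $t_0=-1$ or $t_0\le-n/d$. If $t_0=-n/d$, then the pole is simple and $f$ is of the form $f_d(x-a)+a_0$.
\end{prop}
\begin{proof}
For $m\ge1$, orthogonality of characters gives
$$
\mu_m-p^{-1}\mu_{m-1}=p^{-m}\sum_{u\in(\ZZ/p^m\ZZ)^\times}I(up^{-m}f).
$$
By Theorem \ref{main}(1), the $m$-th coefficient of $(1-T/p)P_{f,p}(T)$ is thus $O(p^{-mn/d})$. This rational function therefore has no pole with $|T|<p^{n/d}$, and at most simple poles with $|T|=p^{n/d}$. The latter are excluded in the situation of Theorem \ref{main}(3).
\end{proof}

\section{Some first estimates}

We collect three estimates. The first says that few polynomials of degree less than $d$ have a large exponential sum. Let $\cP$ be the additive group of polynomials in $n$ variables of degree less than $d$, without constant term and with coefficients in $\QQ_p/\ZZ_p$. Note that $I(P)$ is well defined for $P\in\cP$.

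\begin{lem}\label{lem:mean}
There is $C=C(n,d)$ such that, for every prime $p$,
$$
\sum_{P\in\cP}|I(P)|^{4r}\le C,
$$
and $|I(P)|\le Cp^{-j/(3r)}$ whenever $P$ has order $p^j$ in $\cP$.
\end{lem}
\begin{proof}
Let $K_i=i\binom{i+d-1}{d-2}$. This is the sum of the degrees of the monomials of degree less than $d$ in $i$ variables, and $K_n=K$. Let $J(X)$ be the number of solutions $x_1,\ldots,x_r,\tilde x_1,\ldots,\tilde x_r\in\{1,\ldots,X\}^n$ of
\begin{equation}\label{PV}
\sum_{i=1}^r(x_i^\alpha-\tilde x_i^\alpha)=0\qquad(1\le|\alpha|<d).
\end{equation}
Theorem 1.1 of \cite{GZ} states that
$$
J(X)\ll_{n,d,\varepsilon}X^{rn+\varepsilon}+\sum_{i=1}^nX^{(2r-1)i+n-K_i+\varepsilon}.
$$
As a function of $i$, $K_i$ is a polynomial of degree $d-1$ with non-negative coefficients. Hence $K-K_i\le(n-i)(d-1)K/n=(n-i)r$ for $0\le i\le n$. Consequently $J(X)\ll X^{2rn-K+1/3}$.

Take $X=p^j$, and let $M$ be the number of equations in (\ref{PV}). If the left side of the equation indexed by $\alpha$ is divisible by $X$, then it takes one of $O(X^{|\alpha|-1})$ values. By Cauchy--Schwarz, each tuple of values is taken at most $J(X)$ times. So (\ref{PV}) has $\ll X^{K-M}J(X)$ solutions modulo $X$, and orthogonality gives
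\begin{equation}\label{mean}
\sum_{P\in\cP,\ p^jP=0}|I(P)|^{2r}\ll X^{M-2rn}\cdot X^{K-M}J(X)\ll p^{j/3}.
\end{equation}
Suppose that $P$ has order $p^j>1$. For $1\le l<d$, the $l$-th powers of units take at least $p^j/(4d)$ values modulo $p^j$. So there are at least that many distinct elements $P(ux)$ with $u\in\ZZ_p^\times$, and they all have the same integral. By (\ref{mean}) we get $|I(P)|^{2r}\ll p^{-2j/3}$. This is the second claim. Using (\ref{mean}) once more, the elements of order $p^j$ contribute $\ll p^{-j/3}$ to the sum in the first claim.
\end{proof}

Write $\partial_v$ for the derivative in the direction $v$. Let $U'$ be the set of smooth forms $F$ of degree $d$ such that
\begin{equation}\label{rank}
\dim\Crit(\partial_vF)\le n/2\qquad\text{for all }v\neq0.
\end{equation}
The second estimate is Weyl's inequality, in the manner of Birch \cite{Birch}.

\begin{lem}\label{lem:weyl}
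The set $U'$ is open and dense. Let $F\in U'$ have integer coefficients. Then there is $C=C(F)$ such that
$$
|I(P)|\le Cp^{-2\kappa nl}
$$
for all primes $p$, all $l\in\ZZ$, and all $P\in\QQ_p[x]$ of degree $d-1$ with leading form $p^{-l}\partial_vF$, where $v\in\ZZ_p^n\setminus p\ZZ_p^n$.
\end{lem}
\begin{proof}
The critical loci are cones and $[v]$ runs over a projective space. By semi-continuity of fibre dimension, (\ref{rank}) is therefore an open condition over $\ZZ$. In particular, if it holds for $F$, then it holds for $F$ modulo almost all primes.

To see that it can hold, take $F=\sum_i\ell_i^d$ with $\lfloor3n/2\rfloor$ linear forms $\ell_i$, any $n$ of which are independent. For $v\ne0$, the number $w$ of indices with $\ell_i(v)\ne0$ exceeds $n/2$, and $\Crit(\partial_vF)$ is given by $\sum_i\ell_i(v)\ell_i(x)^{d-2}\ell_i=0$. If $w\le n$, this is a linear space of dimension $n-w$. If $w>n$, it has a finite map to the space of linear relations between those $w$ forms, which has dimension $w-n$. In both cases (\ref{rank}) holds.

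Now fix $F\in U'$. We may suppose that $l>0$. Let $N_v(l)$ be the volume of the set of $y=(y_1,\ldots,y_{d-2})\in(\ZZ_p^n)^{d-2}$ with
\begin{equation}\label{multi}
\partial_{y_1}\cdots\partial_{y_{d-2}}\partial_v\nabla F\equiv0\bmod p^l .
\end{equation}
Differencing $d-2$ times gives $|I(P)|^{2^{d-2}}\le N_v(l)$. Let $Y_v$ be the cone where the left side of (\ref{multi}) vanishes. It meets the diagonal in $\Crit(\partial_vF)$, so it has codimension at least $n/2$.

Suppose that, for some $l_0,l_1\ge1$, all solutions of (\ref{multi}) with $l=l_1$ lie in a union $Z$ of classes modulo $p^{l_0}$ with $\vol Z\le p^{-nl_0/3}$. A homogeneous linear system has at most as many solutions in a coset as in the corresponding subgroup. Apply this to $y_1,\ldots,y_{d-2}$ in turn. We find that the proportion of solutions of (\ref{multi}) in any class modulo $p^{l_0}$ is at most the proportion in the zero class, which is $N_v(l-(d-2)l_0)$. Hence
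$$
N_v(l)\le p^{-nl_0/3}N_v(l-(d-2)l_0)\quad\text{for }l\ge l_1.
$$
By iteration,
\begin{equation}\label{Nl}
N_v(l)\le p^{-n(l-l_1+1)/(3(d-2))}.
\end{equation}

For all large $p$ we can take $l_0=l_1=1$ for every $v$, because $Y_v$ modulo $p$ has bounded degree and codimension at least $n/2$. For each remaining $p$, fix $v_0$. By \cite[Th\'eor\`eme 8]{Serre}, $Y_{v_0}(\ZZ_p)$ meets $O(p^{l_0\dim Y_{v_0}})$ classes modulo $p^{l_0}$. For large $l_0$ their union $Z$ is small enough. The left side of (\ref{multi}) is bounded away from zero on the compact complement of $Z$, uniformly for $v$ near $v_0$, and this provides $l_1$. By compactness in $v$, (\ref{Nl}) then holds with a single $l_1$. The lemma follows since $2\kappa\le1/(3(d-2)2^{d-2})$.
\end{proof}

The third estimate is Deligne's, transferred to $\QQ_p$ as in \cite[Section 3]{CN}.

\begin{lem}\label{lem:deligne}
Let $F$ be smooth. There is $C=C(F)$ such that $|I(g)|\le Cp^{-\lfloor n/2\rfloor}$ for all primes $p$ and all $g$ of level $1$.
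\end{lem}
\begin{proof}
We may discard finitely many primes. Over a local field with valuation ring $\mathcal O$, consider
$$
H(u,P)=\int_{\mathcal O^n}\chi(uF(x)+P(x))\,dx .
$$
Here $u\in\mathcal O^\times$, $\deg P<d$, and $\chi$ is an additive character which is trivial on the maximal ideal but not on $\mathcal O$. By \cite{CL}, $H$ is a motivic exponential function. Theorem 3.1 of \cite{CGH} thus gives $C'$ with the following property for all large $p$. If $|H|\le(d-1)^np^{-\lfloor n/2\rfloor}$ over $\FF_p(\!(\varpi)\!)$ for all $\chi,u,P$, then the same holds over $\QQ_p$ up to the factor $C'$.

Over $\FF_p(\!(\varpi)\!)$ write $x=x_0+\varpi y$ with $x_0\in\FF_p^n$. For fixed $y$, the integrand is $\exp(2\pi iQ(x_0)/p)$, where $Q\in\FF_p[x_0]$ has degree $d$ and its leading form is a nonzero multiple of $F$ modulo $p$. For large $p$, its mean over $x_0$ has modulus at most $(d-1)^np^{-n/2}$ by \cite[Th\'eor\`eme 8.4]{Deligne}.
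\end{proof}

\section{Cancellation outside few residue classes}

In this section we prove the following.

\begin{prop}\label{prop:few}
There are a dense open set $U''$ of forms of degree $d$, defined over $\QQ$, and $C=C(n,d)$ with the following property. For each $F\in U''$ with integer coefficients there are integers $e_p\ge1$, equal to $1$ for almost all primes $p$, as follows. Let $g$ have level $k\ge1$ and let $S\subset\ZZ_p^n$ be a union of classes modulo $p$. Then one can remove at most $p^{\delta n}$ classes from $S$ so that the remaining set $S'$ satisfies
$$
\Big|\int_{S'}\psi(g(x))dx\Big|\le Cp^{-n(k-e_p)/2+\delta nk}.
$$
\end{prop}

The generality of $F$ enters through the next lemma. For $z\in\QQ_p$ let $\omega(z)$ be the mean of $\psi(uz)$ over $u\in\ZZ_p^\times$. The function $\omega$ depends only on $|z|$ and vanishes for $|z|\ge p^2$. Its integral over $p^{-j}\ZZ_p$ is zero for every $j\ge1$.

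\begin{lem}\label{lem:bertini}
Let $\Phi=(\Phi_1,\ldots,\Phi_R)$, $\Theta$ and $\Theta'$ be nonzero tuples of polynomials over $\ZZ$ in $D$ variables. There is a dense open $V\subset\mathbb A^R_\QQ$ such that for each $a\in V\cap\ZZ^R$ there are integers $e_p\ge1$, almost all equal to $1$, with the following property. Let $\Omega\subset\ZZ_p^D$ be such that membership of $x$ in $\Omega$ depends only on $x\bmod p$, $\ord\Theta(x)$ and $\ord\Theta'(x)$. Then, for all $k$,
$$
\Big|\int_\Omega\omega(p^{-k}a\cdot\Phi(x))dx\Big|\le\vol\{x\in\Omega\mid\ord\Phi(x)\ge k-e_p\}.
$$
\end{lem}
\begin{proof}
By \cite{Hir}, take a log resolution $\pi:Y\to\mathbb A^D_\QQ$ of the three ideals $(\Phi)$, $(\Theta)$, $(\Theta')$. Let $E$ be a simple normal crossings divisor supporting their pullbacks and the Jacobian of $\pi$. After removing the fixed part, the $\Phi_i\circ\pi$ span a linear system without base points. Let $H_a$ be the member given by $a$. By Bertini's theorem there is a dense open $V$ such that, for $a\in V$, the divisor $H_a$ is smooth (possibly empty) and $E+H_a$ is reduced with simple normal crossings.

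Fix such an $a$ and a prime $p$. Partition the compact manifold $\pi^{-1}(\ZZ_p^D)$ into finitely many small pieces, each of which is a coset of $p^j\ZZ_p^D$ in local coordinates $y$ adapted to $E+H_a$. We can arrange that $\pi$ is constant modulo $p$ on each piece. We can also arrange that the norms of $\Phi\circ\pi$, $\Theta\circ\pi$, $\Theta'\circ\pi$ and of the Jacobian are constant multiples of norms of monomials in $y$, and that one of the following holds with a constant $\gamma>0$:
\begin{itemize}
\item[(a)] $|a\cdot\Phi\circ\pi|=\gamma\,\|\Phi\circ\pi\|$;
\item[(b)] $|a\cdot\Phi\circ\pi|=\gamma\,\|\Phi\circ\pi\|\,|y_D|$, where $y_D$ runs over $p^j\ZZ_p$ and occurs in none of the monomials.
\end{itemize}
Choose $e_p\ge1$ such that $\gamma p^{e_p}\ge p$ on the pieces of type (a), and $\gamma p^{e_p}\ge p^j$ on those of type (b). Consider the part of a piece where $\ord\Phi\circ\pi<k-e_p$. In case (a) the integrand vanishes there. In case (b) its integral over $y_D$ vanishes. So this part contributes nothing, and the rest is bounded using $|\omega|\le1$.

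For almost all $p$, the map $\pi$ and the divisor $E+H_a$ have good reduction modulo $p$, see \cite[Section 2]{Denef}. We can then take the residue classes of $Y$ as pieces, with $j=1$ and $\gamma=1$. Hence $e_p=1$ is allowed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Partition $\{1,\ldots,n\}$ into at most $5/\delta$ blocks, each of size at most $\delta n/2$. We first work with one block $A$. Write $x=(x_A,x')$ accordingly.

For $w\in\FF_p^A$ put $\nu(w)=(w^\beta)_{|\beta|\le d-1}$. The \emph{rank} of $X\subset\FF_p^A$ is the dimension of the span of $\nu(X)$; it is invariant under translation. Call $w_1,\ldots,w_L$ \emph{independent} if the vectors $\nu(w_i)$ are linearly independent.

\medskip
\emph{Step 1: sets of small rank are small.} Let $X$ have rank less than $L$. The standard monomials of the vanishing ideal of $X$, for any monomial order, form a basis of the functions on $X$. They have exponents less than $p$, and a divisor of a standard monomial is standard. None of them involves $t$ distinct variables, since it would then have $\binom t{d-1}=L$ divisors of degree $d-1$. Hence
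\begin{equation}\label{small}
\#X\le\binom nt p^t\le(ep/\delta^3)^{\delta^3n}\le p^{\delta^2n/5},
\end{equation}
where the last step uses $\delta<10^{-3}$.

\medskip
\emph{Step 2: a lower bound for a moment.} Let $S_w$ be the set of $x\in S$ with $x_A\equiv w\bmod p$. Put
$$
\mu(w)=p^{\#A}\Big|\int_{S_w}\psi(g)\,dx\Big|^2,\qquad \theta=\min_X\sum_{w\notin X}\mu(w),
$$
where $X$ runs over the sets of rank less than $L$. Our aim is to show, for $k>e_p$, that
\begin{equation}\label{theta}
\theta\ll_{n,d}p^{-n(k-e_p)+2\delta nk}.
\end{equation}
We have $\theta\le\sum_w\mu(w)\le\max_B|I_B(g)|^2$, where $B$ runs over the balls of radius $p^{-k}$ in $\ZZ_p^n$. Translate $g$ and $S$, and drop the constant term of $g$. This does not change $\theta$. We may thus suppose that $g=u_0p^{-k}F+P_0$ with $P_0\in\cP$ and
\begin{equation}\label{ball}
|I(P_0(p^kx))|^2\ge\theta .
\end{equation}

For any polynomial $h$ define the non-negative numbers
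$$
\mu_h(w)=\int_{x_A\equiv w}\Big|\int\mathbf 1_S(x)\psi(h(x))\,dx'\Big|^2dx_A,\qquad
W(h)=\sum\mu_h(w_1)\cdots\mu_h(w_L),
$$
where the sum is over independent $w_1,\ldots,w_L$. By Cauchy--Schwarz, $\mu_g\ge\mu$. Given fewer than $L$ points, the $w$ for which $\nu(w)$ lies in the span of their vectors form a set of rank less than $L$. Summing over $w_L,w_{L-1},\ldots,w_1$ in turn, we therefore get $W(g)\ge\theta^L$.

Choose $l\ge k$ such that $P_0$ lies in $\cP_l=\{P\in\cP\mid p^lP=0\}$. Let $\Sigma$ be the mean over $u\in\ZZ_p^\times$ of
$$
\sum_{P\in\cP_l}W(up^{-k}F+P)\,|I(P(p^kx))|^{4r}.
$$
All terms are non-negative and depend only on $u$ modulo $p^k$. By (\ref{ball}),
\begin{equation}\label{lower}
\Sigma\ge p^{-k}\theta^{L+2r}.
\end{equation}

\medskip
\emph{Step 3: an upper bound for the moment.} Use variables $x_i,\tilde x_i\in\ZZ_p^n$ for $1\le i\le L$, where $x_i$ and $\tilde x_i$ share their $A$-coordinates, and $z_j,\tilde z_j\in\ZZ_p^n$ for $1\le j\le2r$. Define
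\begin{align*}
\Phi_\alpha&=\sum_i(x_i^\alpha-\tilde x_i^\alpha)&&(|\alpha|=d),\\
\Theta_\alpha&=\sum_i(x_i^\alpha-\tilde x_i^\alpha)+\sum_j(z_j^\alpha-\tilde z_j^\alpha)&&(1\le|\alpha|<d).
\end{align*}
Let $\Theta'$ be the tuple of all coordinates of the $z_j$ and $\tilde z_j$. These tuples depend only on $n$, $d$ and $A$. Let $U''$ be the intersection, over all blocks, of the open sets given by Lemma \ref{lem:bertini}. Let $a\in U''$ be the coefficient vector of $F$, and let $e_p$ be the maximum over the blocks of the corresponding integers.

Let $\Omega$ be defined by the following conditions: all $x_i,\tilde x_i$ lie in $S$, the reductions of the $x_{i,A}$ are independent, $\ord\Theta\ge l$, and $\ord\Theta'\ge k$. Expanding $\Sigma$ and summing over $P$ gives
$$
\Sigma=\Lambda\int_\Omega\omega(p^{-k}a\cdot\Phi),\qquad\text{where }\Lambda=p^{4rnk}\,\#\cP_l .
$$
By Lemma \ref{lem:bertini}, $\Sigma\le\Lambda\vol\Omega'$, where $\Omega'$ is the part of $\Omega$ with $\ord\Phi\ge k-e_p$.

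On $\Omega'$ we have $\sum_i(x_i^\alpha-\tilde x_i^\alpha)\equiv0\bmod p^{k-e_p}$ for all $|\alpha|\le d$. Taking the monomials which are linear in $x'$, we obtain
$$
\sum_{i=1}^L x_{i,A}^\beta\,(x_i'-\tilde x_i')\equiv0\bmod p^{k-e_p}\qquad(|\beta|\le d-1).
$$
The matrix $(x_{i,A}^\beta)$ has rank $L$ modulo $p$. Hence $x_i'\equiv\tilde x_i'\bmod p^{k-e_p}$ for every $i$. So the tuple $(x_i,\tilde x_i)_i$ is confined to a set of volume at most $p^{-L(n-\#A)(k-e_p)}$.

Fix such a tuple. By orthogonality, $\Lambda$ times the volume of the corresponding fibre of $\Omega'$ is at most
$$
\sum_{P\in\cP_l}|I(P(p^kx))|^{4r}.
$$
The endomorphism $P\mapsto P(p^kx)$ of $\cP$ has a kernel of order $p^{kK}$. So this sum is $\ll p^{kK}$ by Lemma \ref{lem:mean}. Together with (\ref{lower}) we find
$$
\theta^{L+2r}\ll_{n,d}p^{k(K+1)-L(n-\#A)(k-e_p)}.
$$
By (\ref{sizes}) we have $K+1\le\delta n(L+2r)$ and $L(n-\#A)\ge(1-\delta)n(L+2r)$. This proves (\ref{theta}).

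\medskip
\emph{Step 4: conclusion.} The proposition is trivial if $k\le e_p$, so let $k>e_p$. Let $X$ attain the minimum $\theta$. By Cauchy--Schwarz,
$$
\Big|\sum_{w\notin X}\int_{S_w}\psi(g)\,dx\Big|\le\theta^{1/2}\ll p^{-n(k-e_p)/2+\delta nk}.
$$
Put the sets $S_w$ with $w\notin X$ into $S'$, replace $S$ by $\bigcup_{w\in X}S_w$, and repeat with the next block. There are at most $5/\delta$ blocks. So by (\ref{small}), at most $p^{\delta n}$ classes are left after the last one, and $S'$ satisfies the required bound.
\end{proof}

\section{Proof of the main theorem}

Put $U_{n,d}=U'\cap U''$ and fix $F\in U_{n,d}$ with integer coefficients. In this section, $C_p$ stands for constants which depend only on $F$ and $p$, and which are \emph{bounded independently of $p$ when $d\ge5$}.

For $k\ge2$, the bound in Proposition \ref{prop:few} is at most
\begin{equation}\label{gain}
C_p\,p^{-nk/d-nk/40}.
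\end{equation}
For a fixed prime this follows from $1/2\ge1/d+1/20$. For $d\ge5$ and $e_p=1$ it follows, with a uniform constant, from $(k-1)/2\ge k/4\ge k/d+k/20$.

\begin{lem}\label{lem:shell}
Let $g$ have level $m\ge1$. Put $b=\lceil m/d\rceil$ and $S=\ZZ_p^n\setminus p\ZZ_p^n$. Suppose that each ball $B\subset S$ of radius $p^{-b}$ satisfies
\begin{equation}\label{hyp}
|I_B(g)|\le C_p\,p^{-\kappa n(m-b(d-1))}.
\end{equation}
Then
$$
\Big|\int_S\psi(g)\,dx\Big|\le C_p\,b\,p^{-mn/d-\delta nb}.
$$
\end{lem}
\begin{proof}
Put $k_i=m-id$, and let $j\ge0$ be minimal with $k_j\le\max(1,\kappa b/4)$. Then $j\le b$. If $j>0$, apply Proposition \ref{prop:few} to $S$. Then apply it to each removed class, rescaled to $\ZZ_p^n$, and so on, for $j$ rounds in all.

Round $i$, for $0\le i<j$, concerns at most $p^{\delta ni}$ balls of radius $p^{-i}$. On each of them the rescaled polynomial has level $k_i\ge2$. By (\ref{gain}), this round contributes at most
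$$
C_p\,p^{\delta ni-ni-nk_i/d-nk_i/40}\le C_p\,p^{-mn/d+\delta nb-\kappa nb/160}\le C_p\,p^{-mn/d-\delta nb}.
$$

What remains is a union of at most $p^{\delta nb}$ pieces. They are balls of radius $p^{-j}$ inside $S$ if $j>0$, and the single piece is $S$ if $j=0$. Since $p^{-nj}=p^{-mn/d+nk_j/d}$, it suffices to show for each piece $Z$ that
\begin{equation}\label{piece}
p^{nj}\Big|\int_Z\psi(g)\,dx\Big|\le C_p\,p^{-n(2\delta b+k_j/d)}.
\end{equation}
Note that $Z$ is a union of balls as in (\ref{hyp}).

Suppose first that $b\ge4/\kappa$. Then $k_j\le\kappa b/4$ and $m-b(d-1)>b-d\ge b/2$. So (\ref{piece}) follows from (\ref{hyp}).

Now suppose that $b<4/\kappa$. Then $k_j\le1$ and $2\delta b<1/(50d)$. If $k_j<0$, then (\ref{piece}) is trivial. If $k_j=0$, then $m=bd$, and (\ref{hyp}) gives the bound $C_pp^{-\kappa nb}$, which suffices. If $k_j=1$, then Lemma \ref{lem:deligne} bounds the left side of (\ref{piece}) by $Cp^{-\lfloor n/2\rfloor}+p^{-n}$, where the last term accounts for the missing class when $j=0$. This suffices because $1/d+1/(50d)\le0.34$.
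\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_d=F$, let $g=up^{-m}f$ with $u\in\ZZ_p^\times$, and put $b=\lceil m/d\rceil$. Let $\lambda$ be the maximum of $|I_B(g)|$ over the balls $B\subset\ZZ_p^n$ of radius $p^{-b}$. After an integral translation we may suppose that it is attained at $B_0=p^b\ZZ_p^n$.

Let $B=x+p^b\ZZ_p^n$, where $\ord x=o<b$. Then
$$
I_B(g)\overline{I_{B_0}(g)}=\int_{\ZZ_p^n}I(P_z)\,dz,\qquad P_z(y)=g(x+p^bz+p^by)-g(p^by).
$$
The polynomial $P_z$ has degree $d-1$ and leading form $up^{b(d-1)-m}\partial_{x+p^bz}F$, and $\ord(x+p^bz)=o$. By Lemma \ref{lem:weyl} and the choice of $B_0$,
$$
|I_B(g)|^2\le Cp^{-2\kappa n(m-b(d-1)-o)}.
$$
Now $g(p^ox)$ has level $m-od$, and $\lceil(m-od)/d\rceil=b-o$. Moreover,
$$
(m-od)-(b-o)(d-1)=m-b(d-1)-o.
$$
So $g(p^ox)$ satisfies the hypothesis of Lemma \ref{lem:shell}. Writing $i=b-o$, we obtain
\begin{equation}\label{shell}
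\Big|\int_{\ord x=b-i}\psi(g)\,dx\Big|\le C_p\,p^{-mn/d}\,i\,p^{-\delta ni}\qquad(1\le i\le b).
\end{equation}
The ball $B_0$ has volume at most $p^{-mn/d}$. Summing over $i$ therefore gives
$$
E_f(p^m,\xi)\le(1+C_p\,p^{-\delta n})\,p^{-mn/d}
$$
for every $\xi$. This proves (1).

If $d\ge5$, then the $C_p$ are bounded. As $\delta n\ge4$, the product of the factors $1+C_pp^{-\delta n}$ over all primes converges. By the Chinese Remainder Theorem, $E_f(N,\xi)$ is a product of terms $E_f(p^m,\xi_p)$, one for each prime power $p^m$ exactly dividing $N$. This proves (2).

For (3), we allow the constants to depend on $f$. By assumption, the Taylor coefficients of $f$ of orders $1,\ldots,d-1$, viewed as polynomials in the base point, have no common complex zero. So the ideal they generate in $\ZZ[x]$ contains a nonzero integer $R$. Put $\rho=bd-m$, so that $0\le\rho<d$. Modulo $\ZZ_p[y]$ and constants, $g(p^by)$ is an element of $\cP$ of order at least $p^{b-\rho}|R|_p$. Hence $\lambda\ll p^{-(b-\rho)/(3r)}$ by Lemma \ref{lem:mean}.

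The left side of (\ref{shell}) is also at most $p^{-mn/d+ni}\lambda$. Take the geometric mean of this bound, with weight $\delta/3$, and of (\ref{shell}), with weight $1-\delta/3$. Summing over $i$ and adding the contribution of $B_0$, we get
$$
|I(g)|\le p^{-mn/d}\big(p^{-\rho n/d}\lambda+C_p\,p^{-\delta n/3}\lambda^{\delta/3}\big)\le C_p\,p^{-mn/d-\delta b/(9r)}.
$$
Since $b\ge m/d$, this proves (3) with $\eta=\delta/(10rd)$. Indeed, when $d\ge5$ the spare power of $p$ absorbs $C_p$ for all large $p$.
\end{proof}

\begin{rem}
Apart from smoothness, we used two properties of $f_d$. The first is the explicit condition (\ref{rank}). The second is the transversality of $H_a$ in Lemma \ref{lem:bertini}, on resolutions which depend only on $n$ and $d$. No resolution of $f$ itself is needed, and this is why the bounds are uniform in the terms of lower degree.
\end{rem}

\end{document}
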